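# The growth exponent of loop-erased random walk in three dimensions is not stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the edges of $\mathbb Z^3$ conductances that are bounded above and below, and let $\widehat M_n$ be the number of steps taken by the infinite loop-erased random walk to leave the ball of radius $n$. We show that for every $\varepsilon>0$ the conductances can be chosen so that, almost surely,
$$\widehat M_n\ge n^{5/3-\varepsilon}\qquad\text{for all large } n.$$
The exponent $5/3$ cannot be improved, and it is strictly larger than the growth exponent for unit conductances. The growth exponent is therefore not stable under bounded perturbations of the conductances. The same lower bound holds for the quenched mean of $\widehat M_n$ in a uniformly elliptic environment which is a factor of an i.i.d. field.

## 1. Introduction

Loop-erased random walk (LERW), introduced by Lawler [Law80], is the self-avoiding path that remains when the loops of a random walk are removed in the order in which they form. Pemantle [Pem91] and Wilson [Wil96] showed that it describes the branches of the uniform spanning tree. Its basic critical exponent is the *growth exponent*, which relates its length to its diameter. Kenyon [Ken00] proved that this exponent is $5/4$ on $\mathbb Z^2$, and Masson [Mas09] obtained the same value for a general class of planar lattice walks.

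On $\mathbb Z^3$, Shiraishi [Shi18] proved that the LERW takes $n^{\beta+o(1)}$ steps on average to reach distance $n$, for some constant $\beta$. Lawler's estimates [Law99] give $1<\beta\le5/3$, and simulations give $\beta\approx1.624$ [Wil10]. The scaling limit was constructed by Kozma [Koz07]. Cai, Croydon, Li and Shiraishi [CCLS26] recently showed that the same limit arises on a large class of networks, including i.i.d. uniformly elliptic conductances. They point out that this does not identify the growth exponent of those networks.

Here we ask whether $\beta$ survives a bounded change of the conductances, as the order of the heat kernel and of the Green function do [Del99]. Call $\mu=(\mu_e)$ a *$K$-elliptic environment* if $K^{-1}\le\mu_e\le K$ for every nearest-neighbor edge $e$ of $\mathbb Z^3$. Let $\widehat S$ be the loop-erasure of the random walk with these conductances started at $0$, and let $\widehat M_n$ be its exit time from the ball of radius $n$. For unit conductances, $\mathbf E[\widehat M_n]=n^{\beta+o(1)}$. Together, our first two theorems answer the question in the negative.

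**Theorem 1.1.** *For every $\varepsilon>0$ there exist $K,C<\infty$, $\delta>0$ and a $K$-elliptic environment such that for all $n$,*
$$\mathbf P\{\widehat M_n<n^{5/3-\varepsilon}\}\le Cn^{-\delta}.$$
*Moreover, $\liminf_n\log\widehat M_n/\log n\ge5/3-\varepsilon$ almost surely.*

**Theorem 1.2.**

1. *In every $K$-elliptic environment, $\mathbf E[\widehat M_n]\le C(K)\,n^{5/3}$.*
2. *The growth exponent of $\mathbb Z^3$ satisfies $\beta<5/3$.*

Thus $5/3$ is the supremum of the growth exponents of uniformly elliptic environments, and unit conductances do not attain it. Stationarity does not restore the value $\beta$.

**Theorem 1.3.** *For every $\varepsilon>0$ there exist $K<\infty$ and a random $K$-elliptic environment $\mu$, which is a translation-equivariant factor of an i.i.d. field, such that for almost every $\mu$,*
$$\liminf_{n\to\infty}\frac{\log\mathbf E_\mu[\widehat M_n]}{\log n}\ge\frac53-\varepsilon .$$

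**Remarks 1.4.**

1. The environment in Theorem 1.3 is stationary and mixing, so its random walk satisfies a quenched invariance principle (see, e.g., [ADS15]).
2. The constant $K$ in our examples is large. We make no claim about small perturbations or about i.i.d. conductances.
3. Part 1 of Theorem 1.2 is Lawler's three-walk argument [Law99], arranged so as not to use translation invariance.

We now describe the construction. A *block* is a cube with conductances on its edges. A block of side $L$ contains $s^9$ smaller blocks of side $w\asymp L/s^3$, which fill a fixed fraction of its volume. They are stacked in $N=s^8$ *rods* of $s$ blocks each. Thin insulated wires join the ends of the rods to each other, in the pattern of a complete graph, and to the top and bottom of the large block.

The wires are tuned so that a walk crossing the large block visits about $\sqrt N$ rods. On a complete graph this is too few for long loops to be typical. Its loop-erasure should therefore cross about $s\sqrt N=s^5\asymp(L/w)^{5/3}$ small blocks. The same tuning gives the large block conductance of order $L$, like a cube of $\mathbb Z^3$. The construction can thus be repeated without increasing $K$. The use of thin fibers to make a three-dimensional medium imitate an arbitrary network comes from homogenization theory; see [CS02].

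The difficulty is that the wires are neither points nor perfectly insulated, and estimates whose constants depend on $K$ cannot be used once per level. We avoid this by building a piece of the spanning tree from the inside out. Each level then requires only a lower bound on the weight of certain pairs of excursions, which we obtain by comparing Dirichlet forms. A weighted second moment argument gives a long path with positive probability. As in Barlow and Masson's proof of lower tail bounds [BM10], we then iterate this estimate along the LERW.

Sections 2 and 3 contain the facts we need about random walks and spanning trees. Theorem 1.2 is proved in Section 4. We construct the blocks in Section 5 and estimate excursions in them in Section 6. Theorems 1.1 and 1.3 are proved in Section 7.

## 2. Definitions and background for random walks

### 2.1. Networks and excursions

Let $B(x,r)=\{y\in\mathbb Z^3:|y-x|\le r\}$ and $B_r=B(0,r)$, and let $\partial B_r$ be the outer vertex boundary of $B_r$. We identify a box in $\mathbb R^3$ with the lattice points it contains. The third coordinate is called the *height*. We write $\widehat\sigma_r$ for the exit time of $\widehat S$ from $B_r$.

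In a network with conductances $\mu$, put $\pi(x)=\sum_y\mu_{xy}$ and $p(x,y)=\mu_{xy}/\pi(x)$. For a path $\omega$, $p(\omega)$ is the product of its transition probabilities. The Dirichlet form is $\mathcal D(f,g)=\sum_e\mu_e\nabla f(e)\nabla g(e)$, with $\mathcal D(f)=\mathcal D(f,f)$, and $R_{\rm eff}$ is effective resistance. We write $\operatorname{cap}$ for capacity in $\mathbb Z^3$ with unit conductances.

Let $A,A'$ be disjoint subsets of a finite set $V$. An *excursion from $A$ to $A'$ in $V$* is a path $\omega$ from $A$ to $A'$ whose other vertices lie in $V\setminus(A\cup A')$. Its *weight* is $\pi(\omega_0)p(\omega)$, which is unchanged by reversal. Let $\mathcal E_V(A,A')$ be the total weight of these excursions. It is symmetric in $A$ and $A'$. It increases with $A'$, as one sees by stopping an excursion when it hits the larger set.

Let $h$ equal $1$ on $A$, vanish on $A'\cup V^c$, and be harmonic elsewhere. Summation by parts gives
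$$\mathcal E_V(A,A')=-\mathcal D(h,\varphi)\tag{2.1}$$
whenever $\varphi=1$ on $A'$ and $\varphi=0$ on $A\cup V^c$.

### 2.2. Constants

The letters $c,C$ denote positive constants that may change from line to line. They are universal unless we say otherwise. From Section 5 on, $C_s$ may depend on the parameter $s$ of the construction, but not on $K$ or on the level of the block.

### 2.3. Basic facts about elliptic environments

The following are standard consequences of Rayleigh monotonicity and of the Harnack inequality and Gaussian bounds in [Del99].

**Proposition 2.1.** *In a $K$-elliptic environment the following hold, with constants depending on $K$.*

1. *The Green function satisfies $G(x,y)\asymp(1+|x-y|)^{-1}$.*
2. *If $r\ge2$, $A\subset B_{r+1}$ and $n\ge2r$, then $R_{\rm eff}(A,B_n^c)\asymp1/\operatorname{cap}(A)$.*
3. *Let $\theta,\alpha>0$, $\Lambda\ge1$ and $L\ge L(\theta)$. Let $\zeta$ be a path from $y$ to $z$ with at most $\Lambda L$ steps, and suppose that $\operatorname{cap}(A\cap B(z,\theta L/2))\ge\alpha L$. Then the walk from $y$ hits $A$ before leaving the $\theta L$-neighborhood of $\zeta$ with probability at least $e^{-C\Lambda}$, where $C=C(K,\theta,\alpha)$.*

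By subadditivity of capacity, part 3 can be used for any set of diameter at most $L$ and capacity at least $cL$.

To pass from hitting probabilities to excursions, let $A$ lie in a cube $D$, and let $2D$ be the concentric cube of twice the side. If $2D\subset V\setminus A'$, stopping at the faces of $2D$ gives
$$\mathcal E_V(A,A')\ge K^{-1}\operatorname{cap}(A)\,\min_{y}\mathbf P^y\{\text{hit }A'\text{ before }D\cup V^c\},\tag{2.2}$$
where $y$ ranges over those faces.

## 3. Spanning trees and loop-erased walks

### 3.1. Basic properties

Let $T$ be the random spanning tree of a finite connected network $\mathcal G$, with probability proportional to $\prod_{e\in T}\mu_e$. For a set $Y$ of vertices, let $T(Y)$ be the smallest subtree of $T$ containing $Y$. We use the following facts; see [LP16, Chapter 4].

- **(T1)** $T$ can be generated by Wilson's algorithm. In particular, the path between two vertices is a LERW.
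- **(T2)** Given that $T$ contains a forest $F$, the rest of $T$ is the random spanning tree of the contracted network $\mathcal G/F$. Note that $\{T(Y)=t\}=\{t\subset T\}$ for each possible value $t$ of $T(Y)$.
- **(T3)** Increasing functions of disjoint sets of edges are negatively correlated [FM92].
- **(T4)** An increasing event that depends only on edges with both ends in $V$ does not become more likely when the vertices outside $V$ are identified.

**Lemma 3.1.** *Let $t,t'$ be two components of a forest $F$, single vertices being allowed. Let $\mathcal A$ be a family of excursions from $t$ to $t'$ that avoid the other components. Given $F\subset T$, the path of $T$ from $t$ to $t'$ is the loop-erasure of a member of $\mathcal A$ with probability at least*
$$R_{\rm eff}^{\mathcal G/F}(t,t')\times\text{weight}(\mathcal A).$$
*If $\mathcal A$ consists of all excursions with a given starting vertex and $F=t\cup t'$, equality holds.*

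*Proof.* Run the walk on $\mathcal G/F$ from $t$ until it hits $t'$. Its loop-erasure is that of its portion after the last visit to $t$. This portion is an excursion chosen with probability proportional to its weight, and the total weight is $1/R^{\mathcal G/F}_{\rm eff}(t,t')$. Now apply (T1) and (T2). ∎

### 3.2. Links

Let $Q$ be a translate of $[0,L]^3$, where $32$ divides $L$, and measure heights from its bottom. The *ports* $U^-$ and $U^+$ consist of the interior vertices of $Q$ with height less than $L/4$ and greater than $3L/4$, respectively. Let $D^-$ and $D^+$ be the cubes of side $L/16$ centered on the vertical axis of $Q$ at heights $L/8$ and $7L/8$.

For a tree $t$ meeting both ports, the *bridge* of $t$ is the set of edges whose removal separates $t\cap U^-$ from $t\cap U^+$. Every path in $t$ from one port to the other contains the bridge.

**Lemma 3.2.** *There exist $c_1>0$ and $\ell_0$ with the following property. Suppose that $L\ge\ell_0$ and that $\mathcal G$ agrees with $\mathbb Z^3$, with unit conductances, within distance $3L$ of $Q$. Let $y,y'$ be the points of the axis of $Q$ at heights $L/32$ and $31L/32$, and let $t=T(\{y,y'\})$. With probability at least $c_1$, $t$ lies in the interior of $Q$, and $t\cap D^-$, $t\cap D^+$ and the bridge of $t$ all have capacity at least $c_1L$.*

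*Proof.* We use [SS18, Theorem 3.1]. It gives $\eta>0$ and $C$ such that the following holds for the loop-erasure $\gamma$ of simple random walk from $y$, stopped on leaving $B(y,n)$. With probability at least $1-C\epsilon$, from every $x\in B(y,n)$ with $\operatorname{dist}(x,\gamma)\le\epsilon^2n$, an independent walk hits $\gamma$ by the time it leaves $B(x,\sqrt\epsilon n)$ with probability at least $1-\epsilon^\eta$.

By (T4) we may identify the vertices outside $B(y,2L)$. Run Wilson's algorithm rooted there, starting from $y$ and then from $y'$.

With probability at least $c$, the first walk stays within $L/1000$ of the vertical line through $y$ and never falls more than $L/1000$ below its running maximum height. Its loop-erasure $\gamma$ inherits these properties. For a small fixed $\epsilon$, they hold together with the event above, with $n=2L$, with probability at least $c/2$.

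In that case, let $z\in\gamma\cap Q$. A walk from any point of $B(z,2\epsilon^2L)$ hits $\gamma\cap B(z,L/400)$ with probability at least $1/2$. Averaging the last-exit formula over the starting point gives
$$\operatorname{cap}(\gamma\cap B(z,L/400))\ge cL.$$
Also, with probability at least $c$, the walk from $y'$ hits $\gamma$ before moving distance $L/100$. Then $t$ lies in the interior of $Q$ and contains every point of $\gamma$ of height at most $0.95L$. It remains to take $z$ at heights $L/8$, $7L/8$ and $L/2$. ∎

**Definition 3.3.** Put $c_0=c_1/128$. A *link in $Q$* is a tree $t$ in the interior of $Q$ with $\operatorname{cap}(t\cap D^\pm)\ge c_0L$.

### 3.3. Forcing the walk through links

**Definition 3.4.** Let $r\ge2L$ and $R\le\Lambda L$. A *route* with parameters $\theta,\Lambda$ consists of cubes $Q_1,\dots,Q_m\subset B_R\setminus B_{3r}$ of side $L$, at mutual distance more than $3L$, and paths $\zeta_0,\dots,\zeta_m$ outside $B_{2r}$, each with at most $\Lambda L$ steps.

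The path $\zeta_0$ joins $\partial B_{2r}$ to the center of $D_1^-$. For $0<i<m$, $\zeta_i$ joins the centers of $D_i^+$ and $D_{i+1}^-$. The path $\zeta_m$ joins the center of $D_m^+$ to $\partial B_R$.

The *channel* $V_i$ is the union of the $\theta L$-neighborhood of $\zeta_i$ and the ports at its ends. We add $B_{3r}$ to $V_0$ and $B_R^c$ to $V_m$. We require that:

- the channels are disjoint;
- each channel meets the interiors of the cubes only in the ports at its ends;
- no channel other than $V_{i-1}$ and $V_i$ comes within distance $\theta L$ of $Q_i$.

**Proposition 3.5.** *Let $\mu$ be $K$-elliptic, and consider a route with $L\ge L(\theta)$. For each $i$, let $Y_i$ be a set of vertices of $Q_i$ and $\mathcal T_i$ a family of links in $Q_i$. Suppose that $\mathbf P\{T(Y_i)\in\mathcal T_i\}\ge p_0$ in every finite network that agrees with $\mu$ within distance $3L$ of $Q_i$.*

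*Then, given $\widehat S[0,\widehat\sigma_r]$, with probability at least $(p_0e^{-C\Lambda})^m$ the path $\widehat S[0,\widehat\sigma_R]$ contains, for every $i$, the bridge of a member of $\mathcal T_i$. Here $C=C(K,\theta)$.*

*Proof.* Constants in this proof depend on $K$ and $\theta$. Identify the vertices outside $B_n$ to a point $\partial$, and let $\gamma$ be the path of $T$ from $0$ to $\partial$. By transience, the part of $\gamma$ up to its exit from $B_R$ converges in law to $\widehat S[0,\widehat\sigma_R]$ as $n\to\infty$. It therefore suffices to consider $\gamma$ for large $n$.

Let $\eta$ be a possible value of $\widehat S[0,\widehat\sigma_r]$, with last vertex $v$. Let $\alpha$ be the weight of the excursions from $\eta$ to $B_{2r}^c$ that start at $v$. The path $\gamma$ begins with $\eta$ exactly when $\eta\subset T$ and the path from $\eta$ to $\partial$ starts at $v$. By Lemma 3.1 and Proposition 2.1,
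$$\mathbf P\{\gamma\text{ begins with }\eta\}\le C\,\mathbf P\{\eta\subset T\}\,\alpha/\operatorname{cap}(\eta).\tag{3.1}$$

Now condition on $\eta\subset T$. By (T2), with probability at least $p_0^m$ we have $t_i:=T(Y_i)\in\mathcal T_i$ for all $i$. Condition on these trees, and join them one at a time using Lemma 3.1.

The excursions from $\eta$ to $t_1$ in $V_0$ that start at $v$ have weight at least $\alpha e^{-C\Lambda}$, by Proposition 2.1. The resistance between $\eta$ and $t_1$ is at least $R_{\rm eff}(\eta,B_{2r}^c)\ge c/\operatorname{cap}(\eta)$. So the path from $\eta$ to $t_1$ starts at $v$ and lies in $V_0$ with probability at least $e^{-C\Lambda}\alpha/\operatorname{cap}(\eta)$.

For $0<i<m$, the excursions from $t_i$ to $t_{i+1}$ in $V_i$ have weight at least $Le^{-C\Lambda}$, by (2.2) and Proposition 2.1. The resistance between $t_{i+1}$ and the tree built so far is at least $c/L$. To see this, use a test function equal to $1$ on $Q_{i+1}$ and vanishing at distance $\theta L$ from it. The joining path therefore lies in $V_i$ with probability at least $e^{-C\Lambda}$.

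The last path, to $\partial$, is treated in the same way. The resistance is at least $c/R$, and from distance $CR$ the walk avoids $B_R$ with probability at least $1/2$.

If all these events occur, $\gamma$ begins with $\eta$ and crosses each $t_i$ from $U_i^-$ to $U_i^+$ before leaving $B_R$. Dividing by (3.1) completes the proof. ∎

## 4. Upper bounds on the growth exponent

### 4.1. The three-walk inequality

Let $\Omega$ be $\mathbb Z^3$ or a ball around $0$, and let $\gamma$ be the loop-erasure of the walk from $0$, stopped on leaving $\Omega$. For a self-avoiding path $\eta$ from $0$ to $x$ in $\Omega$, let $\nu(\eta)$ be the sum of $p(\omega)$ over paths $\omega$ in $\Omega$ with loop-erasure $\eta$. Let $X(\eta)$ be the probability that the walk from $x$, stopped on leaving $\Omega$, never returns to $\eta$. Then
$$\mathbf P\{\gamma\text{ begins with }\eta\}=\nu(\eta)X(\eta),\qquad\sum_{\eta:\,0\to x}\nu(\eta)=G_\Omega(0,x).$$
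Write $\sum_A$ for the sum over paths $\eta$ ending in $A$. Let $\operatorname{Cap}(A)=\sum_{x\in A}e_A(x)$, where $e_A(x)$ is $\pi(x)$ times the probability that the stopped walk from $x$ never returns to $A$.

**Lemma 4.1.** *For finite $A\subset\Omega$, $\ \sum_A\nu(\eta)X(\eta)^3\le\operatorname{Cap}(A)/\min\pi$.*

*Proof.* For $x\notin F$, the sweeping identity for equilibrium measures gives
$$\operatorname{Cap}(F\cup\{x\})-\operatorname{Cap}(F)=e_{F\cup\{x\}}(x)\,\mathbf P^x\{\text{the stopped walk avoids }F\}.$$
Add the points of $\gamma\cap A$ in the order in which $\gamma$ visits them. The increment at $\gamma_k$ is at least $\pi(\gamma_k)X(\gamma[0,k])^2$, and the increments sum to at most $\operatorname{Cap}(A)$. Take expectations. ∎

*Proof of Theorem 1.2, part 1.* Take $\Omega=\mathbb Z^3$. By Hölder's inequality,
$$\mathbf E[\widehat M_n]\le\sum_{B_n}\nu X\le\Big(\sum_{B_n}\nu X^3\Big)^{1/3}\Big(\sum_{x\in B_n}G(0,x)\Big)^{2/3}\le C(K)\,n^{1/3}n^{4/3}.\qquad∎$$

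### 4.2. Unit conductances

In the rest of this section all conductances equal $1$. We show that $X$ fluctuates too much for Hölder's inequality to be sharp.

Let $\widehat{\mathbf P}$ be the law of $\widehat S$, and write $\widehat{\mathbf P}(\zeta)$ for the probability that $\widehat S$ begins with a translate of $\zeta$. For a path $\zeta$ from $x$, let $\operatorname{Es}_r(\zeta)$ be the probability that a walk from $x$ avoids $\zeta$ after time $0$, both paths being stopped on leaving $B(x,r)$.

Take $\Omega=\{|x|<n\}$ and $A=\{n/4\le|x|\le n/2\}$. We use three known estimates:
$$\mathbf P\{x\in\gamma\}\ge cn^{\beta-3},\tag{4.1}$$
$$\mathbf P\{\gamma\cap B(x,un)\neq\varnothing\}\le Cu^{3-\beta},\tag{4.2}$$
$$\widehat{\mathbf E}[\operatorname{Es}_r]\le Cr^{\beta-2}.\tag{4.3}$$
The first holds for $x\in A$ and large $n$ [HLS24, Theorem 1.3]. The second holds for $x\in A$, $u\le10^{-3}$ and $n\ge n(u)$; it is [HLS24, Proposition 2.9], applied to a finite net of centers. The third is [LS19, Corollary 1.3], combined with the comparison of finite and infinite LERW in [Shi18, Section 6.2].

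The next lemma adapts the comparison of initial segments in [Mas09] and the one-point decomposition in [BM10, Section 5].

**Lemma 4.2.** *Let $\zeta$ be a self-avoiding path from $x$, stopped on leaving $B(x,r)$, where $r\ge2$.*

1. *Let $H\supset B(x,4r)$ be finite. The loop-erasure of the walk from $x$, conditioned to leave $H$ at a given vertex $z$, begins with $\zeta$ with probability at most $C\widehat{\mathbf P}(\zeta)$.*
2. *Let $x\in A$ and $r\le n/100$. The probability that $x\in\gamma$ and the reversal of the part of $\gamma$ from $0$ to $x$ begins with $\zeta$ is at most*
$$Cr^{-1}\,\mathbf P\{\gamma\cap B(x,5r)\ne\varnothing\}\,\widehat{\mathbf P}(\zeta)\operatorname{Es}_r(\zeta).$$

*Proof.* The paths in $H$ with loop-erasure $\zeta$ have total probability $p(\zeta)F_H(\zeta)$. Here $F_H$ increases with $H$ and does not depend on the order of the vertices of $\zeta$ [LL10, Chapter 9].

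The probability in part 1 is $p(\zeta)F_H(\zeta)$ times the ratio
$$\frac{\mathbf P^{y}\{\text{leave }H\text{ at }z\text{ without returning to }\zeta\}}{\mathbf P^x\{\text{leave }H\text{ at }z\}},$$
where $y$ is the last vertex of $\zeta$. By the Harnack inequality, this ratio is at most $C$ times the probability of leaving $B(x,2r)$ without returning to $\zeta$. By transience, the latter is at most $C$ times the probability of never returning. This proves part 1.

For part 2, condition on the part $\eta$ of $\gamma$ up to its first entrance to $B(x,5r)$, at $v$. Let $H=\Omega\setminus\eta$, and let $h(y)$ be the probability that the walk from $y$ leaves $\Omega$ before hitting $\eta$. The probability that $\gamma$ continues with a path $\eta'$ from $v$ to $x$ is
$$p(\eta')F_H(\eta'\setminus\{v\})\,X(\eta\cup\eta')/X(\eta).$$
Suppose the reversal of $\eta'$ begins with $\zeta$. Then $X(\eta\cup\eta')\le C\operatorname{Es}_r(\zeta)h(x)$ by the Harnack inequality. By reversal and part 1, the sum of $p(\eta')F_H(\eta'\setminus\{v\})$ over such $\eta'$ is at most $C\widehat{\mathbf P}(\zeta)\,\mathbf P^x\{\text{leave }H\text{ at }v\}$.

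Let $\alpha$ be the probability that the walk from $v$ reaches $B(x,2r)$ while staying in $H$ after time $0$. By reversal, $\mathbf P^x\{\text{leave }H\text{ at }v\}\le C\alpha/r$. Also $X(\eta)\ge c\alpha h(x)$. Combining these bounds gives part 2. ∎

Fix $\delta>0$. Let $O_r$ be the event that, from every point of $\partial B_r$, an independent walk leaves $B_{10r}$ without hitting $\widehat S[0,\widehat\sigma_{10r}]$ with probability at most $\delta$. Put $\chi_r=\widehat{\mathbf P}\{O_r\mid\widehat S[0,\widehat\sigma_r]\}$.

**Lemma 4.3.** *There exists $c(\delta)>0$ such that $\chi_r\ge c(\delta)$ for all large $r$.*

*Proof.* Let $u$ be a large integer and $L=32\lfloor r/(32u)\rfloor$. Take all translates of $[0,L]^3$ by $10L\mathbb Z^3$ that lie in $B_{6uL}\setminus B_{4uL}$. Joining them by disjoint polygonal arcs gives a route with $R=10r$, for which $m,\theta,\Lambda$ depend only on $u$.

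By Lemma 3.2 and Proposition 3.5, with conditional probability at least $c(u)$, the part of $\widehat S[0,\widehat\sigma_{10r}]$ in each cube has capacity at least $c_1L$. Suppose this happens. Whenever a walk first reaches a radius $4uL+100jL$, $1\le j\le u/100$, it is within $30L$ of one of the cubes. It then hits $\widehat S$ before moving distance $90L$ with probability at least a universal $c$. So $O_r$ occurs if $u=u(\delta)$ is large enough. ∎

*Proof of Theorem 1.2, part 2.* Fix $J\ge1$, let $n$ be large, and put
$$r_j=10^{j-J-5}n,\qquad f=\frac1J\sum_{j=1}^J\frac{\mathbf 1_{O_{r_j}}}{\chi_{r_j}}.$$
Under $\widehat{\mathbf P}$, the summands minus $1$ are martingale differences with variance at most $1/c(\delta)$. Hence $\widehat{\mathbf P}\{f\le1/2\}\le4/(c(\delta)J)$.

For $\eta$ ending at $x\in A$, evaluate $f$ on the reversal of $\eta$, translated to start at $0$. By part 1 of Lemma 4.2, with $H=\Omega\setminus\{0\}$, we have
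$$\sum_A\nu\mathbf 1_{\{f\le1/2\}}\le Cn^2/(c(\delta)J).$$
Hölder's inequality and Lemma 4.1 then give
$$\sum_A\nu X\mathbf 1_{\{f\le1/2\}}\le Cn^{5/3}(c(\delta)J)^{-2/3}.$$

On $O_r$ we have $\operatorname{Es}_{10r}\le\delta\operatorname{Es}_r$, so $\widehat{\mathbf E}[\operatorname{Es}_{10r}\mathbf 1_{O_r}/\chi_r]\le\delta\,\widehat{\mathbf E}[\operatorname{Es}_r]$. Part 2 of Lemma 4.2, (4.2) and (4.3) now give
$$\sum_A\nu Xf\le\frac{Cn^3}{J}\sum_{j=1}^J r_j^{-1}\Big(\frac{r_j}n\Big)^{3-\beta}\delta\,r_j^{\beta-2}=C\delta n^\beta .$$

By (4.1) and the last two bounds, for all large $n$,
$$cn^\beta\le\sum_A\nu X\le C\delta n^\beta+Cn^{5/3}(c(\delta)J)^{-2/3}.$$
Here $c$ and $C$ do not depend on $\delta$ or $J$. Taking $\delta$ small and then $J$ large shows that $\beta\ge5/3$ is impossible. ∎

## 5. Construction of the blocks

### 5.1. Elements

The *inner edges* of a box are those with an endpoint in its interior. If the box is $F\times I$, with $F$ a horizontal square, its *core* is $F'\times I$, where $F'$ is the concentric square of half the side.

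An *element* is such a box with conductances on its inner edges, in which every inner edge not contained in the core has conductance $1/K$. The *conductance of the element* is the effective conductance between its top and bottom faces through its inner edges. We use three kinds.

- The *leads* of the cube $[0,L]^3$ are
$$J^-=[L/4,3L/4]^2\times[0,L/4],\qquad J^+=[L/4,3L/4]^2\times[3L/4,L],$$
with conductance $1$ in their cores. Note that $2D^\pm$ lies in the core of $J^\pm$.
- A *resistor of strength $\lambda$* is a cube of some side $\ell\ge8$ with conductance $4\lambda/\ell$ in its core. Its conductance lies in $[\lambda,2\lambda]$ once $K\ge C\ell/\lambda$.
- *Blocks* are defined below.

### 5.2. The circuit

Let $\Gamma$ be a multiple of $24$; it will be fixed as a universal constant in Proposition 6.3. Let $s\ge\Gamma$ be a multiple of $3$, and set
$$N=s^8,\qquad b=\Gamma s^3,\qquad L_k=b^kL_0 .$$

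A block of level $0$ is a cube of side $L_0$ with conductance $1$ in its core. For $k\ge1$, write $L=L_k$ and $w=L_{k-1}$. A block $Q$ of level $k$ is a cube of side $L$ that realizes the following circuit of *nodes* and elements.

- There are $N$ *rods*. Rod $j$ has nodes $v_{j,0},\dots,v_{j,s}$, and consecutive nodes are joined by a block of level $k-1$. We call $v_{j,0}$ and $v_{j,s}$ its *ends*.
- There are two *poles* $v^-$ and $v^+$, attached to the leads $J^-$ and $J^+$ of $Q$.
- Any two ends of different rods are joined by two resistors in series, each of strength $\lambda_1=w/(sN)$.
- Each end is joined to each pole by two resistors in series, each of strength $\lambda_2=L/N=\Gamma w/s^5$.

The node between two resistors in series is called a *midpoint*.

Divide $Q$ into cubic *cells* of side $\rho\le w/64$. Each node is realized as a face-connected union of closed cells, and the elements are pairwise disjoint. With $Q=[0,L]^3$ and distances in the supremum norm, we require the following.

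- **(G1)** Distinct nodes are at distance at least $4\rho$.
- **(G2)** An element is attached to a node by its top or bottom face. The node contains the layer of cells covering that face, and meets the element only in that face. All nodes to which the element is not attached are at distance at least $4\rho$ from it.
- **(G3)** A rod is a vertical stack of blocks with $v_{j,s}$ on top, and its intermediate nodes are the single layers of cells between the blocks. At the heights between its two ends, nothing else comes within distance $4\rho$ of it.
- **(G4)** Everything except the poles and leads lies in $[3L/8,5L/8]^3$. The poles lie in $[L/4,3L/4]^3$, with $v^-$ at heights at most $5L/8$ and $v^+$ at heights at least $3L/8$.

Such an arrangement exists. Each rod fits in its own $3w\times3w\times3sw$ box, and the cube $[3L/8,5L/8]^3$ holds $(\Gamma/12)^3N$ such boxes. Place small resistors, well apart, in the unused space. Join the layers belonging to each node by polygonal arcs, which in three dimensions can be made disjoint. Then thicken the arcs, refining the cells as needed.

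We choose one arrangement, depending only on $\Gamma$ and $s$, and rescale it for every level. Thus $L/\rho\le C_s$. We take $L_0\ge128\ell_0$ sufficiently divisible for all the boxes used below to have integer corners.

Edges with both endpoints in a node receive conductance $K$. Inner edges of elements receive the conductances of those elements. All other inner edges of $Q$ receive conductance $1/K$. By (G4), $Q$ is again an element.

The conductances in the resistor cores lie between $1/C_s$ and $C_s$ at every level. So for $K$ large in terms of $s$, all conductances in all blocks lie in $[1/K,K]$. At every level, the edges with an endpoint in a port have conductance at most $1$. At level $0$ we also reduce to $1/K$ the conductance of those edges of the leads that are not in the lead cores, so that the leads have the same form at all levels. We assume from now on that $K$ is sufficiently large in terms of $s$.

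### 5.3. The conductance of a block

Write $\mathcal D_E$ for the Dirichlet form on the inner edges of an element $E$.

**Lemma 5.1.** *Let $h$ be a function on $Q$, and let $\bar h_v$ be its mean on a node $v$. Let $E$ be an element of the circuit, or a lead of one of its blocks, with a face attached to $v$. One can change $h$ in $E$, within distance $\rho$ of that face, to a function $h^*$ equal to $\bar h_v$ on the face, in such a way that*
$$\mathcal D_E(h^*-h)\le C_sK^{-1}\mathcal D_Q(h).$$

*Proof.* For $x\in E$ at distance $d\le\rho$ from the face, let $x'\in v$ be its mirror image in the face. Put
$$h^*(x)=h(x)-(1-d/\rho)\,(h(x')-\bar h_v).$$
The conductances in this part of $E$ are at most $C_s$. Therefore
$$\mathcal D_E(h^*-h)\le C_s\sum_{e\subset v}|\nabla h(e)|^2+C_s\rho^{-2}\sum_{x\in v}(h(x)-\bar h_v)^2 .$$
The node is a face-connected union of at most $C_s$ cells, so the Poincaré inequality bounds the second term by a multiple of the first. Its edges have conductance $K$, and the lemma follows. ∎

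**Lemma 5.2.** *A block of side $L$ has conductance between $cL$ and $CL$.*

*Proof.* For the upper bound, use a function of the height that is linear on $[3L/4,L]$ and constant below. At level $0$ the lower bound follows from the column $[3L/8,5L/8]^2\times[0,L]$, in which the conductances are $1$.

At higher levels, let $h$ be $1$ on the top face and $0$ on the bottom face. Apply Lemma 5.1 at every attached face. The result is a function on the circuit, with the nodes now single points, whose energy is at most $4\mathcal D_Q(h)$. In this circuit each lead has conductance at least $cL$. The poles are joined by $2N$ disjoint chains, each made of four resistors of strength $L/N$. Hence $\mathcal D_Q(h)\ge cL$. ∎

## 6. Excursion estimates

Let $Q$ be a block of level $k\ge1$. Call the block between $v_{i,l-1}$ and $v_{i,l}$ *central* if $s/3<l\le2s/3$. Fix such a block $Q'$. Rod $i$ will be called *special*, and the other rods *ordinary*. Fix sets
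$$a^\pm\subset D^\pm(Q),\quad \operatorname{cap}(a^\pm)\ge c_0L,\qquad a'^\pm\subset D^\pm(Q'),\quad\operatorname{cap}(a'^\pm)\ge c_0w .$$
Our aim is to join $a^+$ to $a'^+$ and $a^-$ to $a'^-$ by disjoint excursions.

In this section, replace $Q'$ in the list of elements by its two leads, attached to $v_{i,l}$ and $v_{i,l-1}$. The *zone* of a node is the set of vertices at distance less than $\rho$ from it that are not interior to an element. For a set $\mathcal N$ of nodes, let $V(\mathcal N)$ be the union of their zones and the interiors of the elements attached to them.

Let $\mathcal N^+$ consist of all nodes except the following:

- the pole $v^-$ and the nodes $v_{i,0},\dots,v_{i,l-1}$;
- the midpoints adjacent to $v^-$ or to $v_{i,0}$.

Define $\mathcal N^-$ symmetrically, and put $V^\pm=V(\mathcal N^\pm)$. Both sets lie in the interior of $Q$, and
$$V^\pm\cap U^\mp(Q)=\varnothing,\qquad V^\pm\cap\operatorname{int}Q'\subset U^\pm(Q').\tag{6.1}$$
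For an ordinary rod $j$, let $\mathcal N_j$ consist of its nodes and the midpoints adjacent to its ends.

We state the next two lemmas for the sign $+$. The other sign is symmetric.

Let $\mathcal N$ be $\mathcal N^+$ or $\mathcal N^+\setminus\mathcal N_j$. The *reduced network* consists of the inner edges of the elements attached to $\mathcal N$, omitting those that end on side faces. Each node of $\mathcal N$ becomes a single vertex, and the walk is killed on all top and bottom faces not attached to $\mathcal N$. Let $\mathcal D^{\rm red}$ be its Dirichlet form, and $\mathcal E^{\rm red}_{\mathcal N}$ the weight of its excursions between $a^+$ and $a'^+$.

**Lemma 6.1.** $\ |\mathcal E_{V(\mathcal N)}(a^+,a'^+)-\mathcal E^{\rm red}_{\mathcal N}|\le C_sK^{-1/4}L$.

*Proof.* Let $h$ equal $1$ on $a'^+$, vanish on $a^+$ and outside $V(\mathcal N)$, and be harmonic elsewhere. Let $f$ be the corresponding function on the reduced network. Then $0\le f\le1$, and a test function supported near $D^+(Q')$ gives $\mathcal D^{\rm red}(f)\le Cw$.

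We first extend $f$ to $Q$. Put
$$g(x)=\sum_{v\in\mathcal N}f(v)\,\big(1-\operatorname{dist}(x,v)/\rho\big)_+ .$$
In each element of the reduced network, choose a function $\psi$ of the horizontal coordinates with values in $[0,1]$. It equals $1$ on the core, vanishes on the side faces, and satisfies $|\nabla\psi|\le C/\rho$. Let $\tilde f=\psi f+(1-\psi)g$ in these elements, and $\tilde f=g$ elsewhere. The two definitions agree on the faces.

The function $\tilde f$ has the boundary values of $h$. It is constant on every node and equals $f$ on the cores. Every other edge on which it varies has conductance $1/K$. On those edges, $|\nabla\tilde f|\le|\nabla f|+C/\rho$, with the first term absent if the edge is not in the reduced network. As $h$ minimizes energy,
$$\mathcal D(h)^{1/2}\le\mathcal D^{\rm red}(f)^{1/2}+C_s(L/K)^{1/2}.$$

Conversely, apply Lemma 5.1 to $h$ at every face attached to $\mathcal N$. This gives a function $h^*$ on the reduced network with the boundary values of $f$, and
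$$\mathcal D^{\rm red}(h^*)^{1/2}\le\mathcal D^{\rm red}(f)^{1/2}+C_s(L/K)^{1/2}.$$
Since $f$ is harmonic,
$$\mathcal D^{\rm red}(h^*-f)=\mathcal D^{\rm red}(h^*)-\mathcal D^{\rm red}(f)\le C_sK^{-1/2}L .$$

Finally, take $\varphi$ equal to $1$ on $D^+(Q)$ and supported in $2D^+(Q)$, with $\mathcal D(\varphi)\le CL$. We have $h^*=h$ near its support. By (2.1), the difference in the lemma is $|\mathcal D^{\rm red}(h^*-f,\varphi)|$. The Cauchy–Schwarz inequality finishes the proof. ∎

**Lemma 6.2.** *With $c$ and $C$ independent of $\Gamma$,*
$$\mathcal E^{\rm red}_{\mathcal N^+}\ge\frac{cw}s,\qquad\mathcal E^{\rm red}_{\mathcal N^+}-\mathcal E^{\rm red}_{\mathcal N^+\setminus\mathcal N_j}\le\frac{Cw}{\Gamma s^5}.$$

*Proof.* Observe the walk on the reduced network for $\mathcal N^+$ at the nodes, and stop it when it is killed or hits $a^+\cup a'^+$. This gives a Markov chain. Its jump rates between nodes are the conductances of the elements.

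By (2.2) and Proposition 2.1, used in the core of the lead where the conductances are $1$, the rate from $v^+$ to $a^+$ is at least $cL$. The total rate of stopping from $v^+$ through the lead is at most $CL$, by a linear test function. In the same way, the rate from $v_{i,l}$ to $a'^+$ and the total rate of stopping from $v_{i,l}$ both lie between $cw$ and $Cw$.

An excursion from $a'^+$ to $a^+$ first goes to $v_{i,l}$, which has weight of order $w$. By Lemma 5.2, the part of the rod between $v_{i,l}$ and $v_{i,s}$ has conductance of order $w/s$. The chain from $v_{i,l}$ therefore reaches $v_{i,s}$ with probability of order $1/s$. So it suffices to show that the chain from $v_{i,s}$ ends at $a^+$ with probability at least $c$, and visits $\mathcal N_j$ with probability at most $C/(\Gamma s^4)$.

At an end, the resistors of strength $\lambda_1$ have total conductance of order $w/s$. Also $\lambda_1\le\lambda_2\le w/s$. Thus, with probability at least $c$, the chain from $v_{i,s}$ passes through a midpoint to an ordinary rod.

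After that, it cannot be stopped before it jumps to a midpoint adjacent to $v^+$, to $v^-$, or to the special rod. From any ordinary end, these three kinds of jump have rates of order $\lambda_2$, $\lambda_2$ and $\lambda_1$. With probability at least $c$, the first such jump is of the first kind and is followed by a jump to $v^+$. From $v^+$ the chain goes directly to $a^+$ with probability at least $cL/(CL+4N\lambda_2)\ge c$. This proves the first bound.

For the second, call a jump from an end or from $v^+$ to a midpoint a *move*. A move from an end goes to a midpoint adjacent to $v^-$, and so kills the chain, with probability at least $c\lambda_2s/w=c\Gamma/s^4$. Each visit to $v^+$ stops the chain with probability at least $c$. The expected number of moves is therefore at most $Cs^4/\Gamma$.

The first entrance to $\mathcal N_j$ must be made by a move. A move from outside $\mathcal N_j$ enters it with probability at most $C/N$. Since $N=s^8$, the chain visits $\mathcal N_j$ with probability at most $C/(\Gamma s^4)$. ∎

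**Proposition 6.3.** *The universal constant $\Gamma$ can be chosen so that the following holds. The disjoint pairs $(\omega^+,\omega^-)$, where $\omega^\pm$ is an excursion from $a^\pm$ to $a'^\pm$ in $V^\pm$, have total product weight at least $cw^2/s^2$.*

*Proof.* Suppose that $\omega^+$ and $\omega^-$ share a vertex. We claim that for some ordinary rod $j$, both visit zones of nodes in $\mathcal N_j$.

If the common vertex is in a zone, its node lies in $\mathcal N^+\cap\mathcal N^-$, and hence in some $\mathcal N_j$. Otherwise it is interior to an element attached both to $\mathcal N^+$ and to $\mathcal N^-$. Such an element is either a block of an ordinary rod $j$ or a resistor attached to an end of such a rod. Both of its nodes lie in $\mathcal N_j$, and an excursion can enter it only through one of their zones. This proves the claim.

An excursion that visits a zone of $\mathcal N_j$ is not contained in $V(\mathcal N^\pm\setminus\mathcal N_j)$. Take $K$ so large that the errors in Lemma 6.1 are negligible compared with $w/(\Gamma s^5)$. By Lemma 6.2, the disjoint pairs then have weight at least
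$$\Big(\frac{cw}s\Big)^2-N\Big(\frac{Cw}{\Gamma s^5}\Big)^2=\Big(c^2-\frac{C^2}{\Gamma^2}\Big)\frac{w^2}{s^2}.$$
Choose $\Gamma\ge2C/c$. ∎

## 7. Lower bounds on $\widehat M_n$

### 7.1. Long bridges

Let $Q$ be a block of side $L$. Take the cubes of side $L/128$ concentric with $D^\pm(Q)$, and let $Y^\pm(Q)$ be the pairs of vertices that Lemma 3.2 assigns to them. Put $Y(Q)=Y^+(Q)\cup Y^-(Q)$. We call $Q$ *anchored* if, for both signs, $T(Y^\pm(Q))$ lies in $D^\pm(Q)$ and has capacity at least $c_0L$.

Now let $Q$ have level $k$, and let $\mathcal G$ be any finite connected network containing it. A *chain* is a sequence $x=(Q_0\subset Q_1\subset\dots\subset Q_k=Q)$ in which each $Q_j$ is a central block of $Q_{j+1}$. There are $M^k$ chains, where $M=s^9/3$. Given a chain, put
$$T_j=T\big(Y(Q_0)\cup\dots\cup Y(Q_j)\big).$$
Let $E_j$ be the event that, for all $i\le j$, the block $Q_i$ is anchored and $T_i$ is a link in $Q_i$ whose bridge contains an inner edge of $Q_0$. This event is determined by $T_j$.

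**Proposition 7.1.** *There exist a universal $c_2>0$ and $q_0=q_0(s,K)>0$ such that $\mathbf P(E_0)\ge q_0$ and, on $E_j$,*
$$\mathbf P\{E_{j+1}\mid T_j\}\ge q:=c_2s^{-4}.$$

*Proof.* By Lemma 3.2, there are two paths that would make $Q_0$ anchored. Join the lowest point of the upper one to the highest point of the lower one by an interior path of nonincreasing height that meets them only at its ends. If $T$ contains the resulting tree, then $E_0$ occurs. By (T4), this has probability at least some $q_0>0$ that does not depend on $\mathcal G$.

For the second claim, condition on $T_j=t$. We use Section 6 with $Q_{j+1}$ and $Q_j$ in the roles of $Q$ and $Q'$, and with $a'^\pm=t\cap D^\pm(Q_j)$. By (T2) and Lemma 3.2, $Q_{j+1}$ is anchored with probability at least $c_1^2$. Condition also on $a^\pm=T(Y^\pm(Q_{j+1}))$. We join first $a^+$ and then $a^-$ to $t$, and need a resistance bound for each step.

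For the first step, take a function of the height that equals $1$ across $Q_j$ and vanishes at and beyond the two ends of its rod. Across each other block of the rod, let it change by at most $3/s$, linearly over the top quarter of that block. Multiply it by a horizontal cutoff equal to $1$ on the rod and vanishing at distance $\rho$.

By (G3), this function has energy at most $Cw/s+C_sL/K\le Cw/s$. It equals $1$ on $t$ and $0$ on $a^+\cup a^-$. So in the contracted network,
$$R_{\rm eff}(a^+,t)\ge cs/w.\tag{7.1}$$

Suppose the path $\eta^+$ from $a^+$ to $t$ lies in $V^+$. By (6.1), the tree $t\cup\eta^+\cup a^+$ avoids $U^-(Q_{j+1})$. A test function supported in $2D^-(Q_{j+1})$ then gives
$$R_{\rm eff}(a^-,t\cup\eta^+\cup a^+)\ge c/L.\tag{7.2}$$

Take the pairs of Proposition 6.3, and stop each excursion when it first hits $t$. The resulting pairs are still disjoint, and their total weight has not decreased. Apply Lemma 3.1 twice, using (7.1) and (7.2). With probability at least
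$$\frac{cs}w\cdot\frac cL\cdot\frac{cw^2}{s^2}=\frac{c}{\Gamma s^4},$$
the sets $a^\pm$ are joined to $t$ by disjoint paths $\eta^\pm\subset V^\pm$.

On this event, $T_{j+1}=t\cup\eta^+\cup a^+\cup\eta^-\cup a^-$ is a link in $Q_{j+1}$. By (6.1), $\eta^\pm$ ends in $U^\pm(Q_j)$ and avoids $U^\mp(Q_{j+1})$. The tree $t$ avoids both ports of $Q_{j+1}$. Hence the bridge of $t$ is contained in the bridge of $T_{j+1}$, and $E_{j+1}$ occurs. ∎

**Proposition 7.2.** *For every $\varepsilon>0$, one can choose $s$, $K$ and $p_0,c_3>0$ so that the following holds. For every block $Q$ of level $k$ and every finite network containing it, with probability at least $p_0$, $T(Y(Q))$ is a link in $Q$ whose bridge has at least $c_3b^{(5/3-\varepsilon)k}$ edges.*

*Proof.* We have $q^2M=c_2^2s/3$, $qM=c_2s^5/3$ and $b=\Gamma s^3$. Choose $s$ so large that
$$q^2M\ge2,\qquad qM\ge b^{5/3-\varepsilon},$$
and then choose $K$.

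For a chain $x$ and $j\le k$, define
$$W_x^{j}=\frac{\mathbf 1_{E_j}}{\mathbf P(E_0)\prod_{i=1}^j\mathbf P\{E_i\mid T_{i-1}\}},\qquad W_x=W_x^k .$$
Then $\mathbf E[W^j_x]=1$. Proposition 7.1 gives $W_x\le q^{-(k-j)}W_x^j$ and $W_x\le q_0^{-1}q^{-k}$.

The variable $W^j_x$ is a nonnegative function $\phi(T_j)$, which vanishes unless $T_j$ lies in the interior of $Q_j$. It equals the maximum of $\phi(t)\mathbf 1_{\{t\subset T\}}$ over the possible values $t$ of $T_j$. It is therefore an increasing function of the edges in the interior of $Q_j$.

Suppose that two chains $x,y$ agree above level $j$ and differ at level $j$. Their blocks of level $j$ are disjoint, so (T3) gives
$$\mathbf E[W_xW_y]\le q^{-2(k-j)}\,\mathbf E[W_x^jW_y^j]\le q^{-2(k-j)}.$$
For given $x$, such chains $y$ form a fraction at most $M^{-(k-j-1)}$ of all chains. The average $\overline W=M^{-k}\sum_xW_x$ thus has mean $1$ and satisfies
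$$\mathbf E[\overline W^2]\le q_0^{-1}(qM)^{-k}+M\sum_{j<k}(q^2M)^{-(k-j)}\le q_0^{-1}+M .$$

By the Paley–Zygmund inequality, $\overline W\ge1/2$ with probability at least $p_0=1/(4q_0^{-1}+4M)$. In that case $E_k$ occurs for at least $\frac12q_0(qM)^k$ chains.

For each of these chains, $T_k$ is a link containing $T(Y(Q))$, and $Q$ is anchored. So $T(Y(Q))$ is a link. An edge in the bridge of $T_k$ separates $Y^-(Q)$ from $Y^+(Q)$, and hence belongs to the bridge of $T(Y(Q))$. Different chains supply edges in different blocks of level $0$, which proves the bound. ∎

### 7.2. Proofs of the main theorems

*Proof of Theorem 1.1.* We may assume $\varepsilon<1$. Apply Proposition 7.2 with $\varepsilon/4$. For each $k\ge1$, place a block of level $k$ at $(10L_k,0,0)+[0,L_k]^3$. Give conductance $1$ to all remaining edges.

The $k$th block belongs to a route with $m=1$, $r=2L_k$, $R=20L_k$ and universal $\theta,\Lambda$. Let $F_k$ be the event that
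$$\widehat M_{20L_k}\ge c_3b^{(5/3-\varepsilon/4)k}.$$
By Propositions 3.5 and 7.2, there is $p_1>0$ such that for all large $k$,
$$\mathbf P\{F_k\mid\widehat S[0,\widehat\sigma_{2L_k}]\}\ge p_1 .$$
Since $20L_k\le2L_{k+1}$, the event $F_k$ is determined by $\widehat S[0,\widehat\sigma_{2L_{k+1}}]$.

Given a large $n$, let $k$ be maximal with $20L_k\le n$. The probability that $F_j$ fails for all $(1-\varepsilon/4)k\le j\le k$ is at most $(1-p_1)^{\varepsilon k/4}\le Cn^{-\delta}$, for some $C$ and $\delta>0$ depending on $\varepsilon$. If one of these events occurs, then
$$\widehat M_n\ge c_3b^{(5/3-\varepsilon/4)(1-\varepsilon/4)k}\ge n^{5/3-\varepsilon}.$$
The almost sure statement follows from the Borel–Cantelli lemma along powers of $2$, since $\widehat M_n$ is increasing in $n$. ∎

*Proof of Theorem 1.3.* Take the blocks given by Proposition 7.2. Independently for each $z\in\mathbb Z^3$ and $k\ge1$, *mark* the level $k$ block $z+[0,L_k]^3$ with probability $k^{-9/4}L_k^{-3}$. Almost surely, each edge is an inner edge of only finitely many marked blocks.

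Give each edge its conductance in the marked block of highest level for which it is an inner edge, breaking ties by the lexicographic order of $z$. If there is no such block, give it conductance $1$. This environment is $K$-elliptic and is a factor of the i.i.d. field of marks.

For each large $k$, consider the lexicographically first marked block of level $k$ with $10L_k\le|z|\le k^{4/5}L_k$. The probability that there is none is at most $\exp(-ck^{3/20})$. The probability that it meets another marked block of level at least $k$ is at most $C\sum_{j\ge k}j^{-9/4}\le Ck^{-5/4}$. Both bounds are summable. So almost surely, for all large $k$, this block exists and carries its own conductances.

It belongs to a route with $m=1$, $r=2L_k$, $R=R_k:=2k^{4/5}L_k$, a universal $\theta$ and $\Lambda=Ck^{4/5}$. Propositions 3.5 and 7.2 give
$$\mathbf E_\mu[\widehat M_{R_k}]\ge p_0c_3\,e^{-C(K)k^{4/5}}\,b^{(5/3-\varepsilon)k}.$$
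Since $\log R_k\sim k\log b$ and $\widehat M_n$ is increasing in $n$, the theorem follows. ∎
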